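\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Annuli and rounding error sums]{The Weyl formula for planar annuli of arbitrary radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the remainder in the two-term Weyl formula for the Dirichlet Laplacian on any planar annulus is $O(\mu^{44/71+\eps})$, where $44/71=0.6197\ldots$. The exponents known before were $2/3$ in general and $0.6289\ldots$ under a rationality condition on the radii. The proof rests on a new bound for rounding error sums, which needs no hypothesis on the first derivative. We obtain it from a twelfth and a fourteenth moment of exponential sums averaged over the space of unimodular lattices. As by-products we improve the remainder estimates for disks, balls and spherical shells, and we get the bound $O(X^{22/71+\eps})$ in the Gauss circle problem.
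\end{abstract}

\maketitle

\section{Introduction}

For a bounded domain $D\subset\R^2$ with piecewise smooth boundary, write $\mathscr{N}_D(\mu)$ for the number of Dirichlet eigenvalues that do not exceed $\mu^2$, and define $\mathscr{R}_D(\mu)$ by
\[
\mathscr{N}_D(\mu)=\frac{\mathrm{Area}(D)}{4\pi}\mu^2-\frac{\mathrm{Length}(\partial D)}{4\pi}\mu+\mathscr{R}_D(\mu).
\]
H.~Weyl predicted that $\mathscr{R}_D(\mu)=o(\mu)$, and V.~Ivrii \cite{Iv} confirmed this for smooth domains in which almost no billiard trajectory is periodic. When the variables separate, the eigenvalues behave like lattice points and one can hope to save a power of $\mu$.

The model case is the square, for which estimating $\mathscr{R}_D$ is the Gauss circle problem. Here one expects the bound $O(\mu^{\kappa+\eps})$ with $\kappa=1/2$, while the classical value is $\kappa=2/3$. H.~Iwaniec and C.~Mozzochi \cite{IM} adapted the method of E.~Bombieri and H.~Iwaniec \cite{BI} and reached $7/11$. M.~Huxley \cite{Hux03} obtained $131/208=0.6298\ldots$, and X.~Li and X.~Yang \cite{LY} obtained $0.6289\ldots$. Very recently X.~Cen, X.~Gao, C.~Zhang and J.~Zhang \cite{CGZZ} reached $209/335=0.6238\ldots$, which X.~Wang \cite{Wang} lowered to $293/470=0.6234\ldots$. The last two results rest on estimates for the particular phases that arise from the circle.

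For the disk, the exponent $2/3$ is due to N.~Kuznetsov and B.~Fedosov \cite{KF} and to Y.~Colin de Verdi\`ere \cite{CdV}; it was slightly lowered in \cite{GWW}. J.~Guo, W.~M\"uller, W.~Wang and Z.~Wang \cite{GMWW} then considered the annulus
\[
\mathscr{D}=\{x\in\R^2 : r<|x|<R\},\qquad 0<r<R<\infty,
\]
and proved $\mathscr{R}_{\mathscr{D}}(\mu)=O(\mu^{2/3})$. They obtained Huxley's exponent for disks and for annuli with $\pi^{-1}\arccos(r/R)\in\mathbb{Q}$, and they left open whether this condition is needed. J.~Guo, T.~Jiang, Z.~Wang and X.~Yang \cite{GJWY} replaced Huxley's exponent by that of Li and Yang, and also treated higher dimensions and the Neumann problem. They too require the rationality condition. Thus for all but countably many ratios $r/R$ the exponent has remained $2/3$.

We remove the condition, and at the same time we go below all the exponents listed above. Throughout the paper
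\[
\theta=\frac{44}{71}=0.619718\ldots.
\]

\begin{theorem}\label{thm:annulus}
For all $0<r<R$ and $\eps>0$ we have, as $\mu\to\infty$,
\[
\mathscr{N}_{\mathscr{D}}(\mu)=\frac{R^2-r^2}{4}\mu^2-\frac{R+r}{2}\mu+O_{r,R,\eps}\left(\mu^{\theta+\eps}\right).
\]
\end{theorem}

\begin{remark}
The true exponent is presumably $1/2$. For the disk it cannot be smaller, by a result of S.~Eswarathasan, I.~Polterovich and J.~Toth \cite{EPT}. Our method falls well short of this value, and the question remains open.
\end{remark}

The main work is the following estimate for the function $\rho(x)=[x]-x+1/2$. Nothing is assumed about $f'$, so the arithmetic nature of $\pi^{-1}\arccos(r/R)$, which is a slope in the associated lattice point problem, plays no role.

\begin{theorem}\label{thm:rho}
Let $1\leq N\leq M$ and $C_0\geq1$. Let $f$ be a real $C^4$ function on an interval $I$ of length at most $N$ such that
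\[
\frac{1}{C_0M}\leq|f''|\leq\frac{C_0}{M},\qquad |f'''|\leq\frac{C_0}{MN},\qquad |f^{(4)}|\leq\frac{C_0}{MN^2}.
\]
Then
\[
\sum_{n\in I\cap\Z}\rho(f(n))\ll_{C_0,\eps}M^{\theta+\eps}.
\]
\end{theorem}

\begin{remark}
Let us describe the proof of Theorem \ref{thm:rho} and its sources. As in \cite{IM,Hux96}, the curve is cut into short arcs, each of which is close to a parabola. We send all these parabolas to a fixed one, so that it is the lattice that varies. (For parabolas in the space of lattices, compare N.~Elkies and C.~McMullen \cite{EM}.) H\"older's inequality then leads to a moment of one exponential sum over all unimodular lattices. This step is a version of the double large sieve in the form of J.~Bourgain and N.~Watt \cite{BW}. It uses only the simplest solution of the second spacing problem, which goes back to \cite{BI,IM}.

The moments take the place of the first spacing problem. Decoupling was brought into that problem by Bourgain \cite{Bou} and in \cite{BW}, and estimates for the cone in $\R^3$ underlie \cite{LY,CGZZ}. We add two ideas. First, the average over lattices supplies a cubic term in the phase, and by invariance of the measure it does so again after every rescaling. Decoupling for a cone in $\R^4$ can therefore be iterated, and this gives the twelfth moment. Second, shearing the lattice differentiates the equations of the mean value. A solution at which the next derivative is large does not survive a small shear, while the other solutions satisfy one more equation. This gives the fourteenth moment. The only deep result that we use is the decoupling theorem of J.~Bourgain, C.~Demeter and L.~Guth \cite{BDG}.
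\end{remark}

The same argument covers disks and higher dimensions, where it improves the Dirichlet case of \cite[Theorem 1.1]{GJWY}.

\begin{theorem}\label{thm:shell}
Let $d\geq2$ and $0\leq r<R$. The number of Dirichlet eigenvalues not exceeding $\mu^2$ of the shell $\{x\in\R^d: r<|x|<R\}$, or of the ball of radius $R$ if $r=0$, is
\begin{equation}\label{eq:shell}
\frac{R^d-r^d}{2^d\,\Gamma(d/2+1)^2}\mu^d-\frac{R^{d-1}+r^{d-1}}{2(d-1)!}\mu^{d-1}+O\left(\mu^{d-2+\theta+\eps}\right).
\end{equation}
\end{theorem}

Theorem \ref{thm:rho} applies to the circle as well. The exponent $22/71=0.30985\ldots$ below is to be compared with $293/940=0.31170\ldots$ in \cite{Wang}.

\begin{theorem}\label{thm:circle}
For $X\geq2$,
\[
\#\{(m,n)\in\Z^2: m^2+n^2\leq X\}=\pi X+O_\eps\left(X^{22/71+\eps}\right).
\]
\end{theorem}

\emph{Notations:} We put $e(x)=e^{2\pi ix}$ and $\widehat f(y)=\int f(x)e(-x\cdot y)\dd x$. Both $f\ll g$ and $f=O(g)$ say that $|f|$ is at most a constant times $g$, and $f\asymp g$ stands for $f\ll g\ll f$. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line and on which implied constants may depend. A \emph{polygon} is a bounded intersection of $O(1)$ open or closed half-planes.

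\section{From spectrum counting to rounding error sums}\label{sec:reduction}

In this section $d\geq2$ and $0\leq r<R$ are fixed and $\mu$ is large. Let $\mathscr{N}(\mu)$ be the counting function in Theorem \ref{thm:shell}. As in \cite{GMWW}, set
\[
g(x)=\frac{\sqrt{1-x^2}-x\arccos x}{\pi},\qquad
G(x)=\begin{cases}Rg(x/R)-rg(x/r),&0\leq x<r,\\ Rg(x/R),&r\leq x\leq R.\end{cases}
\]
A reduction to lattice points under the graph of $G$ is carried out in \cite{GMWW,GJWY}. We give a short version based on the phase of the Bessel functions, a tool used for annuli by N.~Filonov, M.~Levitin, I.~Polterovich and D.~Sher \cite{FLPS2}.

Separation of variables gives
\[
\mathscr{N}(\mu)=\sum_{n\geq0}\kappa_n\mathscr{N}_\nu(\mu),\qquad \nu=n+\frac d2-1,
\]
where $\mathscr{N}_\nu$ is the counting function of the radial Bessel problem of order $\nu$, and $\kappa_n$ is the dimension of the space of spherical harmonics of degree $n$. The sequence $\kappa_n$ is nondecreasing. If $d=2$ then $\kappa_0=1$ and $\kappa_n=2$ for $n\geq1$. If $d\geq3$ then
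\begin{equation}\label{eq:kappa}
\kappa_n=\frac{2\nu}{(d-2)!}\prod_{j=1}^{d-3}(n+j)=\frac{2\nu^{d-2}}{(d-2)!}\left(1+O(\nu^{-2})\right).
\end{equation}
Let $c_\nu=0$ for $\nu<r\mu$ and $c_\nu=1/4$ otherwise, and let $\Delta_\nu$ be the distance from $\nu$ to $\{r\mu,R\mu\}$.

\begin{lemma}\label{lem:phase}
If $\nu>R\mu$ then $\mathscr{N}_\nu(\mu)=0$. If $0\leq\nu\leq R\mu$ then
\[
\mathscr{N}_\nu(\mu)=\left[\mu G(\nu/\mu)+c_\nu+O\left(\min\{1,\mu^{1/2}\Delta_\nu^{-3/2}\}\right)\right].
\]
\end{lemma}

\begin{proof}
Let $\vartheta_\nu(x)$ be the continuous argument of $J_\nu(x)+iY_\nu(x)$ with $\vartheta_\nu(0)=-\pi/2$. It is increasing. The radial solution of frequency $\mu$ that vanishes at $s=r$ (or is regular, if $r=0$) is a positive function times $\sin(\vartheta_\nu(\mu s)-\vartheta_\nu(\mu r))$. By Sturm's oscillation theorem,
\begin{equation}\label{eq:sturm}
\mathscr{N}_\nu(\mu)=\left[\left(\vartheta_\nu(R\mu)-\vartheta_\nu(r\mu)\right)/\pi\right].
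\end{equation}
Uniformly for $x>\nu\geq0$ one has (see \cite{FLPS1}, where the constants are explicit)
\[
\vartheta_\nu(x)=\pi xg(\nu/x)-\frac\pi4+O\left(x^{1/2}(x-\nu)^{-3/2}\right).
\]
If $x\geq1$ and $0\leq x-\nu\leq x^{1/3}$, then $xg(\nu/x)\ll1$, and $\vartheta_\nu(x)\ll1$ by monotonicity. For $0<x\leq\nu$ we have $J_\nu(x)>0>Y_\nu(x)$, so $-\pi/2<\vartheta_\nu(x)<0$. In this range Olver's uniform expansions \cite{Olver} give, for large $\nu$ and an absolute constant $c>0$,
\[
\vartheta_\nu(x)+\frac\pi2\leq\frac{J_\nu(x)}{|Y_\nu(x)|}\ll\exp\left(-c(\nu-x)^{3/2}\nu^{-1/2}\right).
\]
The lemma follows on inserting these estimates in \eqref{eq:sturm}.
\end{proof}

Define
\[
\mathcal{S}(\mu)=\sup_{c,\,I}\Big|\sum_{n\geq0,\ \nu\in I}\rho\left(\mu G(\nu/\mu)+c\right)\Big|,
\]
where $c$ runs over $\R$ and $I$ over the subintervals of $[0,R\mu]$.

\begin{proposition}\label{prop:reduction}
The function $\mathscr{N}(\mu)$ differs from the two main terms in \eqref{eq:shell} by $O\left(\mu^{d-2}(\mu^{1/3}+\mathcal{S}(\mu)\log\mu)\right)$.
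\end{proposition}

\begin{proof}
We compare $\mathscr{N}(\mu)$ with
\begin{equation}\label{eq:smooth}
\sum_{\nu\leq R\mu}\kappa_n\left(\mu G(\nu/\mu)+c_\nu-\tfrac12\right).
\end{equation}
The terms with $\Delta_\nu\leq\mu^{1/3}$ contribute $O(\mu^{d-2+1/3})$ to the difference. For dyadic $N\geq\mu^{1/3}$, the $\nu$ with $N<\Delta_\nu\leq2N$ form $O(1)$ intervals on which $c_\nu$ is constant. On each of them $\mathscr{N}_\nu(\mu)$ lies between the two numbers $[\mu G(\nu/\mu)+c_\nu\pm\eta]$, with a constant $\eta\ll\mu^{1/2}N^{-3/2}$. Since $[y]=y-\frac12+\rho(y)$, partial summation shows that such an interval contributes $O(\mu^{d-2}(N\eta+\mathcal{S}(\mu)))$. The sum over $N$ is within the stated error.

The function $G$ is continuous, $G(R)=0$, and $G'$ has bounded variation. By \eqref{eq:kappa} and Euler's summation formula (applied to the sum over $|n|\leq R\mu$ if $d=2$), the sum \eqref{eq:smooth} equals
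\[
\frac{2}{(d-2)!}\left(\mu^d\int_0^Rx^{d-2}G(x)\dd x-\frac{R^{d-1}+r^{d-1}}{4(d-1)}\mu^{d-1}\right)+O(\mu^{d-2}\log\mu).
\]
The integral is $(R^d-r^d)\int_0^1x^{d-2}g(x)\dd x$, and two integrations by parts give
\[
\frac{2}{(d-2)!}\int_0^1x^{d-2}g(x)\dd x=\frac{2}{\pi\, d!}\int_0^1\frac{x^d\dd x}{\sqrt{1-x^2}}=\frac{1}{2^d\,\Gamma(d/2+1)^2}.\qedhere
\]
\end{proof}

\section{Mean values on the space of lattices}\label{sec:lattices}

From now on $\Lambda$ is a lattice of covolume one in $\R^2$, and $\mathrm{d}\Lambda$ is the $SL_2(\R)$-invariant probability measure on the space of such lattices. The dual lattice $\Lambda^*$ is $\Lambda$ rotated by a right angle. By Siegel's mean value theorem \cite{Siegel}, the mean number of nonzero points of $\Lambda$ in a measurable set is the area of that set. If $\lambda$ is the length of a shortest nonzero vector of $\Lambda$, we put
\[
V(\Lambda)=\max\{1,\lambda^{-2}\}.
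\]
Then $V(A\Lambda)\leq\|A\|^2V(\Lambda)$ for $A\in SL_2(\R)$, and $\int V^{1/2}\dd\Lambda<\infty$ by Siegel's theorem. The lattice lies on parallel lines at distance $1/\lambda$, with spacing $\lambda$ on each line. Hence
\begin{equation}\label{eq:count}
\#\{\xi\in\Lambda:|\xi|\leq L\}\ll L^2V(\Lambda)^{1/2}\qquad(L\geq1).
\end{equation}
We shall use the unimodular maps
\[
D_{t,a}\,\xi=\left(\xi_1/a,\ a(\xi_2-t\xi_1)\right),\qquad
S_{u,\gamma}\,\xi=\left(u^{-1/3}(\xi_1+\gamma\xi_2),\ u^{1/3}\xi_2\right).
\]
The next inequality is of a type familiar from the work of A.~Eskin, G.~Margulis and S.~Mozes \cite{EMM}.

\begin{lemma}\label{lem:height}
For $a\geq1$ and $C\geq1$ we have $\int_{-C}^{C}V(D_{t,a}\Lambda)\dd t\ll_C V(\Lambda)\log 2a$.
\end{lemma}

\begin{proof}
We have $V(D_{t,a}\Lambda)\leq1+\sum|D_{t,a}v|^{-2}$, where the sum is over the $v\in\Lambda$ with $0<|v|\ll a$. If $|v_2|\leq2C|v_1|$ then $\int_\R|D_{t,a}v|^{-2}\dd t=\pi v_1^{-2}\ll|v|^{-2}$. Otherwise $|D_{t,a}v|\gg|v|$ for $|t|\leq C$. So it suffices to bound $\sum|v|^{-2}$. The vectors with $|v|<1$ are multiples of a shortest one and contribute $O(V)$. By \eqref{eq:count}, each of the remaining $O(\log 2a)$ dyadic ranges contributes $O(V^{1/2})$.
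\end{proof}

For a parameter $C\geq2$ consider the trapezoid
\[
\Omega=\Omega_C=\{(s,st):1/C\leq s\leq C,\ |t|\leq C\}.
\]
Points of $L\Omega$ are written as $\xi=L(s,st)$. We suppress $C$ by means of the following convention. \emph{An inequality between two quantities that depend on $C$ means that for every value of $C$ on the left it holds with a suitably large value on the right.} Implied constants, and a small constant $c>0$, may depend on $C$. Each proof chains together only $O_\eps(1)$ such inequalities.

Let $p\in\{12,14\}$. For a bounded Borel function $b$ on $\R^2$ with bounded support we define
\[
\|b\|_{\Lambda}^p=\int_{\R^2/\Lambda^*}\Big|\sum_{\xi\in\Lambda}b(\xi)e(x\cdot\xi)\Big|^p\dd x,\qquad
\cM_p(b)=\int\|b\|_\Lambda^p\,V(\Lambda)^{1-p/2}\dd\Lambda.
\]
The norm does not change when $b$ is multiplied by a linear phase, and $\|b\circ A\|_\Lambda=\|b\|_{A\Lambda}$. Thus $\cM_p(b\circ A)\asymp\cM_p(b)$ for bounded $A\in SL_2(\R)$. If $|b|\leq\mathbf{1}_{L\Omega}$ and $L\geq1$, then $\|b\|_\Lambda^p\leq(\#(\Lambda\cap L\Omega))^{p-1}$. So \eqref{eq:count} and Siegel's theorem give the trivial bound
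\begin{equation}\label{eq:trivial}
\cM_p(b)\ll L^{2p-2}.
\end{equation}

\begin{lemma}\label{lem:mult}
\textup{(i)} If $\Pi$ is a polygon, then $\|\mathbf{1}_\Pi b\|_\Lambda\ll\|b\|_\Lambda$.

\textup{(ii)} If $b$ is supported in $L\Omega_C$ and $\omega$ is a real function on $\Omega_{2C}$ of $C^2$ norm at most $B$, then $\|b\,e(\omega(\cdot/L))\|_\Lambda\ll(1+B)^2\|b\|_\Lambda$.
\end{lemma}

\begin{proof}
(i) It is enough to treat a half-plane. Only finitely many $\xi$ occur, so we may take it to be $\{\xi\cdot v>\alpha\}$ with $v\in\Lambda^*$. Apply M.~Riesz's theorem on partial sums of Fourier series on each circle $\{x+yv: y\in\R/\Z\}$, and integrate over $x$.

(ii) Multiply $e(\omega)$ by a smooth cutoff that equals $1$ on $\Omega_C$ and is supported in $\Omega_{2C}$. The product has Sobolev $H^2$ norm $O((1+B)^2)$, so its Fourier transform has $L^1$ norm $O((1+B)^2)$. Now use Fourier inversion and Minkowski's inequality.
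\end{proof}

Put $\psi(\xi)=\xi_2^2/\xi_1$. The moments that we need are
\[
\cI_p(L,P)=\cM_p(b_{L,P}),\qquad b_{L,P}=\mathbf{1}_{L\Omega}\,e(P\psi/L)=\mathbf{1}_{L\Omega}\,e(Pst^2).
\]
Note that $\psi\circ D_{y,1}-\psi$ is linear and that
\begin{equation}\label{eq:psi}
\psi(S_{u,\gamma}\xi)/L=\frac{ust^2}{1+\gamma t}.
\end{equation}
By the invariance of $\cM_p$ and Lemma \ref{lem:mult}(i), it follows that
\begin{equation}\label{eq:move}
\cI_p(L,P)\ll\cM_p\left(\mathbf{1}_{L\Omega}\,e\Big(\frac{Pust^2}{1+\gamma t}\Big)\right)\ll\cI_p(L,P)
\qquad(\tfrac12\leq u\leq2,\ |\gamma|\leq c).
\end{equation}

Next we bring in decoupling. Fix a function $\chi$ on $\R$ such that $\widehat\chi$ is smooth, even, nonnegative, compactly supported and positive on $[-C,C]$. Then $w=\chi^p$ is a nonnegative Schwartz function with $w(0)>0$, and $\widehat w$ has the properties just listed for $\widehat\chi$. For $k\in\{3,4\}$, $X=(X_2,\dots,X_k)$ and $y=(y_2,\dots,y_k)$ put
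\[
w_X(y)=\prod_{j=2}^k\frac{w(y_j/X_j)}{X_j},\qquad b_y=b\,e\left(s(y_2t^2+\dots+y_kt^k)\right).
\]
Given $0<\sigma\leq1$ and $\tau\in\sigma\Z$, let $b_{y,\tau}$ be the restriction of $b_y$ to $\tau\leq t<\tau+\sigma$, and let $D_\tau=D_{\tau,\sigma^{-1/2}}$. This map sends $L(s,st)$ to $L\sigma^{1/2}(s,st')$, where $t=\tau+\sigma t'$.

\begin{proposition}\label{prop:dec}
Let $p\leq k(k+1)$ and $X_2,\dots,X_k\geq\sigma^{-k}$. If $b$ is supported in $L\Omega$, then
\[
\int\cM_p(b_y)w_X(y)\dd y\ll\sigma^{-p/2-\eps}\max_\tau\int\cM_p\left(b_{y,\tau}\circ D_\tau^{-1}\right)w_X(y)\dd y.
\]
\end{proposition}

\begin{proof}
Fix $\Lambda$ and set $B_\tau^p=\int\|b_{y,\tau}\|_\Lambda^p\,w_X\dd y$ and $V_\tau=V(D_\tau\Lambda)$. Only $O(1/\sigma)$ values of $\tau$ occur. For large $U$ the functions
\[
\chi(x_1/U)\chi(x_2/U)\prod_j\chi(y_j/X_j)\sum_{\xi\in\Lambda}b_{y,\tau}(\xi)e(x\cdot\xi)
\]
of the variables $(Lx_1,Lx_2,y)$ satisfy the hypothesis of Lemma \ref{lem:cone}. The sums over $\xi$ are periodic in $x$. Letting $U\to\infty$ and then using H\"older's inequality, we get
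\[
\int\|b_y\|_\Lambda^p\,w_X\dd y\ll\sigma^{-\eps}\Big(\sum_\tau B_\tau^2\Big)^{p/2}
\leq\sigma^{-\eps}\Big(\sum_\tau V_\tau\Big)^{p/2-1}\sum_\tau B_\tau^pV_\tau^{1-p/2}.
\]
Since $V(D_{t,\sigma^{-1/2}}\Lambda)\asymp V_\tau$ for $|t-\tau|\leq\sigma$, Lemma \ref{lem:height} gives $\sum V_\tau\ll\sigma^{-1-\eps}V(\Lambda)$. Now multiply by $V(\Lambda)^{1-p/2}$, integrate over $\Lambda$, and take $D_\tau\Lambda$ as the new variable in the term with index $\tau$.
\end{proof}

\section{The twelfth moment}\label{sec:twelve}

We first show that $L$ and $P$ can be lowered, with $L^4/P$ fixed, at almost no cost.

\begin{lemma}\label{lem:descent}
Let $\delta>0$, $1\leq P^\delta\leq P_1\leq P$ and $L_1=L(P_1/P)^{1/4}$. Then
\[
L^{-12}\cI_{12}(L,P)\ll_{\delta}P^\eps L_1^{-12}\cI_{12}(L_1,P_1).
\]
\end{lemma}

\begin{proof}
We may assume that $P_1\geq P^{2/3}$, since the general case follows by $O_\delta(1)$ applications of this one. Put $\sigma=(P_1/P)^{1/2}$, so that $\sigma^{-3}\leq P^{1/2}$. Take $k=3$, $X_2=X_3=\sigma^{-3}$ and $b=b_{L,P}$.

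For $|y|\leq c\sigma^{-3}$ set $u=1+y_2/P$ and $\gamma=-y_3/(uP)$. Then
\[
\frac{Pust^2}{1+\gamma t}=s\left((P+y_2)t^2+y_3t^3\right)+\frac{y_3^2}{uP}\cdot\frac{st^4}{1+\gamma t},
\]
and the last term is bounded in $C^2$. So \eqref{eq:move} and Lemma \ref{lem:mult} give $\cI_{12}(L,P)\ll\cM_{12}(b_y)$ for these $y$. Hence
\[
\cI_{12}(L,P)\ll\int\cM_{12}(b_y)w_X(y)\dd y.
\]

Now let $y$ be arbitrary and put $z=1+\sigma^3|y|$. Up to a linear phase, $b_{y,\tau}\circ D_\tau^{-1}$ is the restriction to a polygon in $L_1\Omega$ of the function
\[
L_1(s,st)\mapsto e\left(s(P't^2+\sigma^3y_3t^3)\right),\qquad P'=P_1+\sigma^2(y_2+3\tau y_3).
\]
Lemma \ref{lem:mult} removes the polygon and the cubic term at the cost of a factor $O(z^{O(1)})$. If $|y|\leq cP$, then $\frac12\leq P'/P_1\leq2$, and \eqref{eq:move} lets us replace $P'$ by $P_1$. If $|y|>cP$, then $P'-P_1\ll\sigma^2|y|\ll z^2$, and Lemma \ref{lem:mult}(ii) does the same. In both cases
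\[
\cM_{12}(b_{y,\tau}\circ D_\tau^{-1})\ll z^{O(1)}\cI_{12}(L_1,P_1).
\]
As $w$ decays rapidly and $\sigma^{-6}=(L/L_1)^{12}$, Proposition \ref{prop:dec} completes the proof.
\end{proof}

If $L^4/P$ is large, we stop the descent when a neighbourhood of the parabola rarely contains three lattice points. The use of triangles in the next proof is classical; compare \cite{SD}.

\begin{lemma}\label{lem:base}
For $K\geq1$, $L=K^4$ and $P=K^5$ we have $\cI_{12}(L,P)\ll L^{12}K^{15+\eps}$.
\end{lemma}

\begin{proof}
By \eqref{eq:trivial} we may assume that $K$ is large. Let $\beta(s,t)$ be smooth, compactly supported in $s>0$ and equal to $1$ on $\Omega$. By \eqref{eq:move} and Lemma \ref{lem:mult}(i) it suffices to bound the mean of $\cM_{12}(\beta\,e(uPst^2))$ over $1\leq u\leq2$. Poisson summation turns the sum over $\xi\in\Lambda$ into
\[
L^2\sum_{z\in x+\Lambda^*}\iint s\beta(s,t)\,e\left(s\left(z^\flat+uP(t-z^\sharp)^2\right)\right)\dd s\dd t,
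\]
where $z^\sharp=-z_2/(2uK)$ and $z^\flat=L(z_1-z_2^2/(4uK))$. If $\widetilde\beta$ is the Fourier transform of $s\beta$ in $t$, the double integral equals
\[
e(1/8)\iint(2usP)^{-1/2}\,\widetilde\beta(s,\eta)\,e\Big(-\frac{\eta^2}{4usP}\Big)e(sz^\flat+\eta z^\sharp)\dd s\dd\eta.
\]
This is $O_B(P^{-1/2}(1+|z^\sharp|+|z^\flat|)^{-B})$ for every $B$. For integers $i,j$, the region $|z^\sharp-i|\leq\frac12$, $|z^\flat-j|\leq1$ is the image of
\[
\mathcal{U}=\left\{z: |z_2|\leq uK,\ |z_1-z_2^2/(4uK)|\leq1/L\right\}
\]
under a shear of norm $O(1+|i|)$ followed by a translation. Such maps preserve the distribution of $x+\Lambda^*$. By Minkowski's inequality, and since $L^{24}P^{-6}=L^{12}K^{18}$, it is therefore enough to prove
\begin{equation}\label{eq:m12}
\mathbb{E}\left(m^{12}V(\Lambda)^{-5}\right)\ll K^{-3}\log K,\qquad m=\#\left((x+\Lambda)\cap\mathcal{U}\right).
\end{equation}
Here $\mathbb{E}$ is the mean over $u$, $\Lambda$ and $x\in\R^2/\Lambda$. The mean of $m$ over $x$ alone is the area of $\mathcal{U}$, which is $O(K^{-3})$.

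A line meets $\mathcal{U}$ in at most two segments, each of length $O((K/L)^{1/2})=O(K^{-3/2})$. Suppose first that $V>cK^3$. Then the points of $x+\Lambda$ in $\mathcal{U}$ lie on $O(1)$ lines, so $m\ll1+K^{-3/2}V^{1/2}\ll V^{1/2}$. These lattices contribute $\ll\mathbb{E}(mV^{1/2})\ll K^{-3}$ to \eqref{eq:m12}.

If $V\leq cK^3$, no three points of $(x+\Lambda)\cap\mathcal{U}$ are collinear. Write three such points as $z$, $z+v'$, $z+v$ with $0\leq v_2'\leq v_2$. Then $n=\det(v,v')$ is a nonzero integer, and
\begin{equation}\label{eq:triangle}
v_1=\frac{v_2(2z_2+v_2)}{4uK}+O\Big(\frac1L\Big),\qquad
n=\frac{v_2v_2'(v_2-v_2')}{4uK}+O\Big(\frac{v_2}{L}\Big).
\end{equation}
In particular $v_2\gg K^{1/3}$, which shows that $m\ll K^{2/3}$. Also $|v'|\ll|v|\ll K$. Thus $m^{12}\ll m+K^6m_3$, where $m_3$ is the number of triples.

Fix $\Lambda$, $v$ and $v'$. The second relation in \eqref{eq:triangle} confines $u$ to a set of measure $O(v_2/(L|n|))$. For given $u$, the first confines $z\in\mathcal{U}$ to a set of area $O(K/(L^2v_2))$. So the pair $(v,v')$ contributes $O(KL^{-3}/|n|)$ to the mean of $m_3$ over $u$ and $x$. If $v$ is $j$ times a primitive vector, then $j$ divides $n$, and each value of $n$ arises from $O(j)$ vectors $v'$. Hence $\sum_{v'}1/|n|\ll\log K$. Summing over $v$ by Siegel's theorem, we find that the mean of $m_3$ over the lattices in question is $\ll K^3L^{-3}\log K=K^{-9}\log K$. This proves \eqref{eq:m12}.
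\end{proof}

\begin{proposition}\label{prop:twelve}
If $L\geq1$ and $P\geq L^{5/4}$, then
\[
\cI_{12}(L,P)\ll P^\eps L^{12}\left(1+L^4/P\right)^{15/11}.
\]
\end{proposition}

\begin{proof}
Put $Z=L^4/P$ and let $\delta>0$ be small. If $Z\leq P^\delta$, apply Lemma \ref{lem:descent} with $P_1=\max\{1/Z,P^\delta\}$. Then $1\leq L_1\leq P^{\delta/2}$, and \eqref{eq:trivial} gives $\cI_{12}(L,P)\ll L^{12}P^{5\delta+\eps}$. If $Z>P^\delta$, put $K=Z^{1/11}$ and $P_1=K^5$. Then $P^{5\delta/11}\leq P_1\leq P$ and $L_1=K^4$, so Lemmas \ref{lem:descent} and \ref{lem:base} apply.
\end{proof}

\section{The fourteenth moment}\label{sec:fourteen}

Let $L\geq1$. By a \emph{tuple} we mean $p$ points $\xi^i=L(s_i,s_it_i)$ of $\Lambda\cap L\Omega$ with $\sum_{i}(-1)^i\xi^i=0$. For a tuple, $j\geq2$ and $|\gamma|\leq c$ we set
\[
\zeta_j(\gamma)=\sum_{i=1}^p(-1)^i\frac{s_it_i^j}{(1+\gamma t_i)^{j-1}},\qquad \zeta_j=\zeta_j(0).
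\]
Then
\begin{equation}\label{eq:derivative}
\zeta_j(\gamma)\ll_j1,\qquad \zeta_j'(\gamma)=(1-j)\zeta_{j+1}(\gamma).
\end{equation}
These are rational functions of bounded degree, so a set of the form $\{|\zeta_{j+1}(\gamma)|\geq\beta\}$ consists of $O(1)$ intervals. It follows that
\begin{equation}\label{eq:sublevel}
\operatorname{meas}\{|\gamma|\leq c: |\zeta_j(\gamma)|\leq\alpha,\ |\zeta_{j+1}(\gamma)|\geq\beta\}\ll\alpha/\beta.
\end{equation}
For a function $\Psi$ on tuples write
\[
\langle\Psi\rangle_p=\int\sum_{\text{tuples}}\Psi\cdot V(\Lambda)^{1-p/2}\dd\Lambda.
\]
We call this the \emph{mass} of a set of tuples if $\Psi$ is its indicator function. By \eqref{eq:trivial} the total mass is $O(L^{2p-2})$. The number $\zeta_j(\gamma)$ is the value of $\zeta_j$ for the tuple $(S_{1,\gamma}\xi^i)$ in $S_{1,\gamma}\Lambda$. So for every nonnegative function $\Psi$ of $\zeta=(\zeta_2,\zeta_3,\zeta_4)$,
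\begin{equation}\label{eq:shear}
\langle\Psi(\zeta)\rangle_p\ll\langle\Psi(\zeta(\gamma))\rangle_p\ll\langle\Psi(\zeta)\rangle_p\qquad(|\gamma|\leq c).
\end{equation}

For $2\leq k\leq4$ and $X_2\geq\dots\geq X_k\geq1$, let $\cJ_p(L;X_2,\dots,X_k)$ be the mass of the tuples with $|\zeta_j|\leq C/X_j$ for $2\leq j\leq k$. Let $k\geq3$ and $b=\mathbf{1}_{L\Omega}$. Expanding the $p$th power we see that
\[
\cJ_p(L;X)\ll\int\cM_p(b_y)w_X(y)\dd y=\Big\langle\prod_j\widehat w(X_j\zeta_j)\Big\rangle_p\ll\cJ_p(L;X).
\]
This has two consequences. Estimating two of the fourteen factors by \eqref{eq:count} gives
\begin{equation}\label{eq:14to12}
\cJ_{14}(L;X)\ll L^4\cJ_{12}(L;X).
\end{equation}
If $p\leq k(k+1)$ and $\sigma=X_k^{-1/k}\geq L^{-2}$, then Proposition \ref{prop:dec} gives
\begin{equation}\label{eq:rescale}
\cJ_p(L;X_2,\dots,X_k)\ll\sigma^{-p/2-\eps}\cJ_p\left(L\sigma^{1/2};X_2\sigma^2,\dots,X_{k-1}\sigma^{k-1}\right).
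\end{equation}
Indeed, $D_\tau$ changes $\zeta_j$ into $\sigma^{-j}\sum_{l=2}^j\binom jl(-\tau)^{j-l}\zeta_l$, which is $O(\sigma^{-j}/X_j)$ because the $X_l$ decrease.

\begin{lemma}\label{lem:J12}
If $X_2\geq X_3\geq1$ and $X_2X_3=L^{10}$, then $\cJ_{12}(L;X_2,X_3)\ll L^{12+\eps}$.
\end{lemma}

\begin{proof}
With $\sigma=X_3^{-1/3}$ we have $X_2\sigma^2=(L\sigma^{1/2})^{10}$. So by \eqref{eq:rescale} it suffices to prove $\cJ_{12}(L;L^{10})\ll L^{12+\eps}$. Let $\alpha$ be the infimum of the $\alpha'\geq0$ such that $\cJ_{12}(L;L^{10})\ll L^{12+\alpha'}$ for every $C$. We know that $\alpha\leq10$.

Let $0<\delta<1$ and $\sigma=L^{-2\delta}$. Averaging \eqref{eq:shear} over $\gamma$ and using \eqref{eq:sublevel}, we see that the tuples with $\zeta_2\ll L^{-10}$ and $|\zeta_3|\geq\sigma^3$ have mass
\[
\ll L^{22}\cdot L^{-10}\sigma^{-3}=L^{12+6\delta}.
\]
By \eqref{eq:rescale}, those with $|\zeta_3|<\sigma^3$ have mass $\ll\sigma^{-6-\eps}\cJ_{12}(L_1;L_1^{10})$, where $L_1=L^{1-\delta}$. Hence $\alpha\leq\max\{6\delta,(1-\delta)\alpha\}$ for every $\delta$, and $\alpha=0$.
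\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $1\leq B\leq L^2$ and $X_3\geq B^{1/3}L^{10/3}$. For $p=14$, the tuples with
\begin{equation}\label{eq:fine}
\zeta_2\ll L^{-20/3},\qquad\zeta_3\ll1/X_3,\qquad|\zeta_4|\asymp1/B
\end{equation}
have mass $O(L^{58/3+\eps}B^{1/3}/X_3)$.
\end{lemma}

\begin{proof}
Fix any tuple. By \eqref{eq:sublevel}, the set of $|\gamma|\leq c/2$ for which $\zeta(\gamma)$ satisfies \eqref{eq:fine} has measure $O(B/X_3)$. Suppose that it contains a point $\gamma_0$. Put $\eta=B^{2/3}L^{-10/3}$, so that $\eta\leq1/B$. For $|\gamma-\gamma_0|\leq c\eta/2$ we deduce from \eqref{eq:derivative} first that $\zeta_4(\gamma)\ll1/B$, and then that
\begin{equation}\label{eq:coarse}
\zeta_3(\gamma)\ll B^{-1/3}L^{-10/3},\qquad\zeta_2(\gamma)\ll B^{1/3}L^{-20/3}.
\end{equation}
So for every tuple the measure of the first set is at most $O(B/(\eta X_3))$ times the measure of the set of $|\gamma|\leq c$ that satisfy \eqref{eq:coarse}. By \eqref{eq:shear} the mass in question is
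\[
\ll\frac{B^{1/3}L^{10/3}}{X_3}\,\cJ_{14}\left(L;B^{-1/3}L^{20/3},B^{1/3}L^{10/3}\right).
\]
The last factor is $O(L^{16+\eps})$ by \eqref{eq:14to12} and Lemma \ref{lem:J12}.
\end{proof}

\begin{lemma}\label{lem:J14}
We have $\cJ_{14}(L;L^{20/3},L^6)\ll L^{14+\eps}$.
\end{lemma}

\begin{proof}
Let $\alpha\leq12$ be the infimum of the $\alpha'\geq0$ for which the left side is $O(L^{14+\alpha'})$ for every $C$. By Lemma \ref{lem:nondeg} and a dyadic decomposition, the tuples with $|\zeta_4|>L^{-2}$ contribute $O(L^{14+\eps})$. To the others we apply \eqref{eq:rescale} with $k=4$ and $\sigma=L^{-1/2}$. With $L_1=L^{3/4}$ they contribute
\[
\ll\sigma^{-7-\eps}\cJ_{14}(L_1;L^{17/3},L^{9/2})\leq\sigma^{-7-\eps}\cJ_{14}(L_1;L_1^{20/3},L_1^6).
\]
Hence $\alpha\leq3\alpha/4$, and $\alpha=0$.
\end{proof}

\begin{proposition}\label{prop:fourteen}
If $L\geq1$ and $P\geq L^{10.1}$, then
\[
\cI_{14}(L,P)\ll P^\eps\left(L^{14}+L^{58/3}P^{-1/2}\right).
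\]
\end{proposition}

\begin{proof}
Let $\varphi\geq0$ be a fixed smooth bump function supported in $[1,2]\times[-c/2,c/2]$. Averaging \eqref{eq:move} and expanding the fourteenth power gives
\[
\cI_{14}(L,P)\ll\langle|\Theta|\rangle_{14},\qquad\Theta=\iint\varphi(u,\gamma)\,e(Pu\zeta_2(\gamma))\dd u\dd\gamma.
\]
Put $\beta(\gamma)=|\zeta_4(\gamma)|+L^{-2}$ and
\[
\Xi(\gamma)=1+P|\zeta_2(\gamma)|+(P/\beta(\gamma))^{1/2}|\zeta_3(\gamma)|.
\]
We claim that for every $n$
\begin{equation}\label{eq:osc}
\Theta\ll_n\int_{-c}^{c}\Xi(\gamma)^{-n}\dd\gamma.
\end{equation}

To see this, take a smooth partition of unity in $\gamma$ with intervals of length $\asymp L^{-2}$ inside $[-c,c]$. On each of them $\beta$ is constant up to a bounded factor, by \eqref{eq:derivative}. Partition each further into intervals of length $\ell\asymp(P\beta)^{-1/2}\ll L^{-4}$. On such an interval write $\gamma=\gamma_0+\ell y$. Then
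\[
P\zeta_2(\gamma)=P\zeta_2(\gamma_0)-P\ell\zeta_3(\gamma_0)y+\omega(y),
\]
where $\omega$ and all its derivatives are bounded, because $P\ell^2\beta\ll1$ and $P\ell^3\ll1$. In particular $\Xi(\gamma)\asymp\Xi(\gamma_0)$ on the interval. Absorb $e(u\omega(y))$ into the amplitude. The remaining phase is linear in the variables $(u,uy)$, so the interval contributes $O_n(\ell\,\Xi(\gamma_0)^{-n})$. Summation gives \eqref{eq:osc}.

By \eqref{eq:shear} we now have $\cI_{14}(L,P)\ll_n\langle\Xi(0)^{-n}\rangle_{14}$. Let $0<\delta<1/300$ and $P_1=P^{1-2\delta}$, so that $P_1\geq L^{10}$. If $n$ is large, the tuples with $\Xi(0)>P^\delta$ contribute $O(1)$. The others satisfy
\[
|\zeta_2|\leq1/P_1,\qquad|\zeta_3|\leq\left((|\zeta_4|+L^{-2})/P_1\right)^{1/2}.
\]
Those with $|\zeta_4|\leq L^{-2}$ have $\zeta_3\ll L^{-6}$, and their mass is $O(L^{14+\eps})$ by Lemma \ref{lem:J14}. For those with $|\zeta_4|\asymp1/B$, where $1\leq B\leq L^2$, Lemma \ref{lem:nondeg} with $X_3=(P_1B)^{1/2}$ gives the mass $O(L^{58/3+\eps}P_1^{-1/2}B^{-1/6})$. It remains to sum over dyadic $B$ and to take $\delta$ small.
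\end{proof}

\section{Double exponential sums}\label{sec:sums}

Let $I\subset[0,1]$ be a closed interval and let $\phi\in C^4(I)$ be real, with $|\phi''|\asymp1$ and $\phi''',\phi^{(4)}\ll1$. Let $M,H\geq1$ and let $\Pi$ be a polygon all of whose points $(h,m)$ satisfy $h\asymp H$ and $m/h\in I$. In this section we estimate
\[
W=\sum_{(h,m)\in\Pi\cap\Z^2}e\left(Mh\phi(m/h)\right).
\]
The bounds depend on $\phi$ and $\Pi$ only through the implied constants in these hypotheses. We write $T=MH$.

\begin{proposition}\label{prop:transfer}
Let $T^{1/8}\leq Q\leq\min\{T^{1/5},H\}$, $L=H/Q$ and $P=T/Q^4$. Then for $p\in\{12,14\}$
\[
|W|^p\ll T^\eps Q^{2p-2}L^2P^2\,\cI_p(L,P).
\]
\end{proposition}

\begin{proof}
Note that $Q\leq P\leq Q^4$. We may assume that $Q$ is large and, by conjugation, that $\phi''>0$. Extend $\phi$ by its Taylor polynomials of degree four at the endpoints. The hypotheses then persist in a fixed neighbourhood of $I$. Let $W_t$ be the part of $W$ with $t\leq m/h<t+Q^{-2}$, so that
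\begin{equation}\label{eq:average}
W=Q^2\int W_t\dd t.
\end{equation}
Here and below $t$ and $t'$ run over the $Q^{-2}$-neighbourhood of $I$.

\emph{Step 1. Normalizing the short sums.} Put
\[
a=a(t)=Q\Big(\frac{\phi''(t)}2\Big)^{1/3},\qquad\gamma_t=-\frac{\phi'''(t)}{3a^2\phi''(t)},\qquad A_t=S_{1,\gamma_t}D_{t,a},
\]
and let $\Lambda_t=A_t\Z^2$ and $V_t=V(\Lambda_t)$. As $V_t\asymp V(D_{t,Q}\Z^2)$, Lemma \ref{lem:height} gives
\begin{equation}\label{eq:Vt}
\int V_t\dd t\ll\log Q.
\end{equation}
If $D_{t,a}(h,m)=L(s,sy)$, then $h=aLs$ and $m/h=t+y/a^2$. By Taylor's formula, $Mh\phi(m/h)$ is the sum of a linear function, of $Ps(y^2-\gamma_ty^3)$, and of an error of $C^2$ norm $O(P/Q^4)=O(1)$ in $(s,y)$. With an error of the same kind the middle term equals $Psy^2/(1+\gamma_ty)$, which is $P\psi(A_t(h,m))/L$ by \eqref{eq:psi}. Thus
\[
W_t=\sum_{\xi\in\Lambda_t}b(\xi),\qquad b=\mathbf{1}_{\Pi_t}\,e\left(P\psi/L+\text{linear}+\omega(\cdot/L)\right),
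\]
where $\Pi_t\subset L\Omega$ is a polygon and $\omega$ is bounded in $C^2$.

The $(p/2)$th power of $\sum b(\xi)e(x\cdot\xi)$ has $O(L^2V_t^{1/2})$ frequencies, by \eqref{eq:count}. So the Cauchy--Schwarz inequality gives $|W_t|^p\ll L^2V_t^{1/2}\|b\|_{\Lambda_t}^p$. Let
\[
\mathcal{B}=\{D_{y,1}S_{u,\gamma}: |y|\leq1,\ |u-1|\leq1/P,\ |\gamma|\leq1/P\}\subset SL_2(\R).
\]
Its Haar measure is $\asymp P^{-2}$. For $A\in\mathcal{B}$, the function $P(\psi\circ A-\psi)$ is linear up to an error that is bounded in $C^2(\Omega_{2C})$. Hence $\|b\|_{\Lambda_t}\ll\|b_{L,P}\|_{A\Lambda_t}$ by Lemma \ref{lem:mult}. Averaging over $A\in\mathcal{B}$, we obtain
\begin{equation}\label{eq:unfold}
|W_t|^pV_t^{(1-p)/2}\ll L^2P^2\int n_t(\Lambda)\,\|b_{L,P}\|_\Lambda^p\,V(\Lambda)^{1-p/2}\dd\Lambda,
\end{equation}
where $n_t(\Lambda)=\#\{A\in\mathcal{B}: A\Lambda_t=\Lambda\}$.

\emph{Step 2. Counting overlaps.} Define
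\[
m_t=1+Q^2\int\#\{A\in\mathcal{B}^{-1}\mathcal{B}: A\Lambda_{t'}=\Lambda_t\}\dd t'.
\]
We show that
\begin{equation}\label{eq:overlap}
\int m_t\dd t\ll1.
\end{equation}
A matrix counted here has the form $A=A_tUA_{t'}^{-1}$ with $U=\left(\begin{smallmatrix}i&j\\k&l\end{smallmatrix}\right)\in SL_2(\Z)$. Since $P\geq Q$ and $\gamma_t,\gamma_{t'}\ll Q^{-2}$, the matrix $D_{t,a}UD_{t',a'}^{-1}$, where $a'=a(t')$, is within $O(1/Q)$ of a bounded lower triangular unipotent matrix. Its entries give
\begin{gather*}
i+jt'=\frac{a}{a'}+O(Q^{-1}),\qquad j\ll Q,\qquad l-jt\ll1,\\
t=\frac{k+lt'}{i+jt'}+O(Q^{-2}).
\end{gather*}
So $i,l\ll1+|j|$. As $il-jk=1$, and $k\ll1$ if $j=0$, there are $O(1+|j|)$ matrices $U$ with a given $j$. For fixed $U$ and $t'$, the variable $t$ lies in an interval of length $O(Q^{-2})$.

Let $(t_1,t_1')$ and $(t_2,t_2')$ be two solutions for the same $U$. Since $i+jt'\asymp1$ for both, the last relation shows that $t_1-t_2\ll|t_1'-t_2'|+Q^{-2}$. Since $a(t)/Q$ is Lipschitz, the first relation now gives
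\[
j(t_1'-t_2')\ll|t_1'-t_2'|+Q^{-1}.
\]
So if $|j|$ exceeds a suitable constant, $t'$ lies in an interval of length $O(1/(Q|j|))$. Therefore $\int m_t\dd t\ll1+\sum_{1\leq j\ll Q}j/(Qj)\ll1$, which is \eqref{eq:overlap}.

\emph{Step 3. Conclusion.} If $n_t(\Lambda)\neq0$, then $m_t\geq Q^2\int n_{t'}(\Lambda)\dd t'$. Hence $\int n_t(\Lambda)m_t^{-1}\dd t\leq Q^{-2}$ for every $\Lambda$, and \eqref{eq:unfold} yields
\[
\int\Phi_t\dd t\ll Q^{-2}L^2P^2\cI_p(L,P),\qquad\Phi_t=|W_t|^pV_t^{(1-p)/2}m_t^{-1}.
\]
Now $|W_t|\leq\Phi_t^{1/p}V_t^{1/2}m_t^{1/p}$ and $1/p+1/2+1/p<1$. The proposition follows from \eqref{eq:average}, H\"older's inequality, \eqref{eq:Vt} and \eqref{eq:overlap}.
\end{proof}

\begin{theorem}\label{thm:W}
For $1\leq H\leq M^{1/2}$ we have
\[
E:=M^{1/2}H^{-3/2}|W|\ll M^\eps\left(M^{\theta}+M^{73/132}H^{23/132}\right).
\]
\end{theorem}

\begin{proof}
We omit factors $M^\eps$. If $H\leq M^{17/71}$, the trivial bound gives $E\ll(MH)^{1/2}\leq M^\theta$.

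Whenever their hypotheses hold, Propositions \ref{prop:transfer} and \ref{prop:fourteen} give
\begin{equation}\label{eq:W14}
|W|^{14}\ll Q^2H^{16}T^2+Q^{-4/3}H^{64/3}T^{3/2}.
\end{equation}
The two terms are equal for $Q=Q_0:=H^{8/5}T^{-3/20}$.

If $M^{17/71}\leq H\leq M^{7/25}$, take $Q=Q_0$. Then $T^{1/8}\leq Q\leq T^{1/5}$, $L=(M/H^3)^{3/20}\geq1$ and $P=L^{32/3}$. So \eqref{eq:W14} applies, and
\[
E^{14}\ll M^{87/10}H^{-1/10}\leq M^{616/71}=M^{14\theta}.
\]

If $M^{7/25}\leq H\leq M^{20/71}$, take $Q=T^{1/5}\leq Q_0$. Then $L\geq1$ and $P=Q\geq L^{91/9}\geq L^{10.1}$. The second term in \eqref{eq:W14} dominates, and
\[
E^{14}\ll M^{247/30}H^{47/30}\leq M^{18477/2130}\leq M^{14\theta}.
\]

If $M^{20/71}\leq H\leq M^{1/2}$, take $Q=T^{1/5}$ again. Then $L\geq1$, $P\geq L^{5/4}$ and $L^4/P=H^3/M$. Propositions \ref{prop:transfer} and \ref{prop:twelve} give $|W|^{12}\ll H^{14}T^2(1+H^3/M)^{15/11}$, that is,
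\[
E\ll M^{2/3}H^{-1/6}\left(1+H^3/M\right)^{5/44}\ll M^\theta+M^{73/132}H^{23/132}.\qedhere
\]
\end{proof}

\section{Rounding error sums and proof of Theorem \ref{thm:annulus}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:rho}]
We may assume that $M$ is large and $I$ is closed. Put $\delta=N/M$ and $H_0=M^{1-\theta}=M^{27/71}$. For $y\geq0$ we have
\[
\rho(x-y)-y\leq\rho(x)\leq\rho(x+y)+y.
\]
Average this against $H_0\varphi(H_0y)$, where $\varphi\geq0$ is smooth, has integral one and is supported in $[0,1]$. Up to $O(1/H_0)$, we find that $\rho(x)$ lies between the two series
\[
\sum_{h\neq0}\frac{\widehat\varphi(\pm h/H_0)}{2\pi ih}e(hx).
\]
The resulting error is $O(N/H_0)=O(M^\theta)$, and the terms with $|h|>H_0M^\eps$ are negligible. By conjugation it suffices to consider $h>0$.

Define $f^*$ on $f'(I)$, an interval of length $O(\delta)$, by $f^*(f'(x))=f(x)-xf'(x)$. Then $(f^*)''(f'(x))=-1/f''(x)$, so
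\begin{equation}\label{eq:legendre}
|(f^*)''|\asymp M,\qquad(f^*)'''\ll M/\delta,\qquad(f^*)^{(4)}\ll M/\delta^2.
\end{equation}
Under our hypotheses van der Corput's transformation \cite[Lemma 3.6]{GK} reads
\[
\sum_{n\in I}e(hf(n))=\frac{e(\pm1/8)}{h^{1/2}}\sum_{m/h\in f'(I)}\Big|(f^*)''\Big(\frac mh\Big)\Big|^{1/2}e\Big(hf^*\Big(\frac mh\Big)\Big)+O\Big(\sqrt{M/h}+\log2h\Big).
\]
The error terms contribute $O(M^{1/2})$ in total. Split the range of $h$ dyadically and remove the weights by partial summation in $h$ and in $m/h$. It remains to show that
\begin{equation}\label{eq:goal}
M^{1/2}H^{-3/2}\Big|\sum_{H\leq h\leq H'}\ \sum_{m/h\in I_1}e\left(hf^*(m/h)\right)\Big|\ll M^{\theta+\eps}
\end{equation}
for $1\leq H\leq H_0M^\eps$, $H'\leq2H$ and intervals $I_1\subset f'(I)$. If $H\leq1/\delta$, the sum has $O(H)$ terms and \eqref{eq:goal} is clear. So let $H>1/\delta$.

Consider the gaps of the Farey sequence of order $\lceil1/\delta\rceil$ that meet $I_1$. Write the endpoints of a gap as $a/q$ and $a_0/q_0$ with $q\leq q_0$. Then $q_0\asymp1/\delta$, and the gap has length $1/(qq_0)\ll\delta$. The total length of these gaps is $O(\delta)$, so
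\begin{equation}\label{eq:gaps}
\sum_{\text{gaps}}1/q\ll1.
\end{equation}
Subdivide a gap into half-open pieces at the points $a_j/q_j$, where $a_j=a_0+ja$ and $q_j=q_0+jq$ for $j\geq0$. Call the piece between $a_j/q_j$ and $a_{j+1}/q_{j+1}$ \emph{regular} if $q_j\leq H^{1/2}$.

We have $|a_j/q_j-a/q|=1/(qq_j)$. So if $m/h$ lies in the gap but in no regular piece, then $|qm-ah|\leq2H^{1/2}$. Each value of $qm-ah$ determines $h$ modulo $q$, and $q\ll H$. Hence there are $O(H^{3/2}/q)$ such pairs. By \eqref{eq:gaps} they contribute $O(M^{1/2})$ to \eqref{eq:goal} in total.

On a regular piece we make the unimodular substitution
\[
(h,m)=h'(q_j,a_j)+m'(q,a).
\]
Then $t=m'/h'$ lies in $[0,1]$, $h'\asymp H_j:=H/q_j$, and $(h',m')$ runs over the integer points of a polygon. With $M_j=M/q_j^3$ and $\lambda(t)=(a_j+at)/(q_j+qt)$, the phase becomes $M_jh'\phi(t)$, where
\[
\phi(t)=\frac{(q_j+qt)f^*(\lambda(t))}{M_j},\qquad
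\phi''(t)=\frac{(f^*)''(\lambda(t))}{M(1+qt/q_j)^3}.
\]
Since $\lambda',\lambda''\ll q_j^{-2}\ll\delta^2$, it follows from \eqref{eq:legendre} that $\phi$ satisfies the hypotheses of Section \ref{sec:sums} uniformly. For small $\eps$ we have $H^2q_j\leq H^{5/2}\leq M$, so $1\leq H_j\leq M_j^{1/2}$. Moreover $M^{1/2}H^{-3/2}=M_j^{1/2}H_j^{-3/2}$ and $3\theta>11/6$. By Theorem \ref{thm:W} the piece contributes
\[
\ll M^\eps q_j^{-11/6}\left(M^\theta+M^{73/132}H_0^{23/132}\right)\ll M^{\theta+\eps}q_j^{-11/6},
\]
because $73\cdot71+23\cdot27=5804<5808=132\cdot44$. Finally $q_j\geq(j+1)q$, so $\sum_jq_j^{-11/6}\ll1/q$. Together with \eqref{eq:gaps} this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:annulus} and \ref{thm:shell}]
The first theorem is a special case of the second. By Proposition \ref{prop:reduction} we only have to show that $\mathcal{S}(\mu)\ll\mu^{\theta+\eps}$. We have
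\[
\pi G''(x)=\begin{cases}(R^2-x^2)^{-1/2}-(r^2-x^2)^{-1/2},&0\leq x<r,\\(R^2-x^2)^{-1/2},&r<x<R.\end{cases}
\]
Put $x_1=r$ in the first case and $x_1=R$ in the second. In the first case the first term is at most $r/R$ times the second in size. So in both cases
\[
|G''(x)|\asymp(x_1-x)^{-1/2},\qquad G^{(j)}(x)\ll(x_1-x)^{3/2-j}\quad(j=3,4).
\]
Apart from $O(1)$ terms, a sum in the definition of $\mathcal{S}(\mu)$ splits into $O(\log\mu)$ sums over intervals on which one of the two cases holds and $N\leq x_1\mu-\nu\leq2N$, with $1\leq N\leq R\mu$. On such an interval the function $f(n)=\mu G((n+d/2-1)/\mu)+c$ satisfies the hypotheses of Theorem \ref{thm:rho} with $M=(R\mu N)^{1/2}\leq R\mu$, uniformly in $c$. The required bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
By the symmetries of the circle and Euler's summation formula, the number of lattice points is
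\[
\pi X+8\sum_{1\leq n\leq\sqrt{X/2}}\rho\left(\sqrt{X-n^2}\right)+O(1).
\]
Apply Theorem \ref{thm:rho} with $N=M=\sqrt X$.
\end{proof}

\appendix

\section{Decoupling for cones}

We use the theorem of Bourgain, Demeter and Guth \cite{BDG} in the following standard form; see also \cite{Dem,GLYZ}. Let $k\geq2$, $2\leq p\leq k(k+1)$ and $K\in\mathbb{N}$. Suppose that for $1\leq i\leq K$ the Fourier transform of $f_i\in L^p(\R^k)$ is supported within $O(K^{-k})$ of the arc $\{(t,\dots,t^k):(i-1)/K\leq t\leq i/K\}$. Then
\begin{equation}\label{eq:BDG}
\Big\|\sum_if_i\Big\|_p\ll K^\eps\Big(\sum_i\|f_i\|_p^2\Big)^{1/2}.
\end{equation}
The corresponding statement for the cone $\Gamma(s,t)=s(1,t,\dots,t^k)$ is known. It follows by an argument of M.~Pramanik and A.~Seeger \cite{PS} and of Bourgain and Demeter \cite{BD}, which we recall.

\begin{lemma}\label{lem:cone}
Let $2\leq p\leq k(k+1)$ and $0<\sigma\leq1$. For $\tau\in\sigma\Z$ with $\tau\ll1$, let $f_\tau$ be a Schwartz function on $\R^{k+1}$ whose Fourier transform is supported within $O(\sigma^k)$ of $\{\Gamma(s,t): s\asymp1,\ \tau\leq t\leq\tau+\sigma\}$. Then
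\[
\Big\|\sum_\tau f_\tau\Big\|_p\ll\sigma^{-\eps}\Big(\sum_\tau\|f_\tau\|_p^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix a large integer $n$ and let $K=\lceil\sigma^{-1/n}\rceil$. We may assume that $\sigma$ is small. A smooth partition of unity in the first frequency variable acts boundedly on $L^p$. So at the cost of a factor $O(K^k)$ we may assume that this variable is $s_0+O(K^{-k})$ for some $s_0\asymp1$, and that $\tau$ runs over a block of $K^n$ consecutive values.

Consider a block of $K^j$ consecutive values, $1\leq j\leq n$. It corresponds to an interval $[t_0,t_0+\lambda]$ with $\lambda=K^j\sigma\ll_n1$. The linear map that sends $\Gamma(s,t_0+\lambda t)$ to $\Gamma(s,t)$ has norm $O(\lambda^{-k})$. After this map, the frequencies of the $i$th sub-block of $K^{j-1}$ values lie within $O(K^{-k})$ of $\{\Gamma(s_0,t):(i-1)/K\leq t\leq i/K\}$. Fix the first space variable, apply \eqref{eq:BDG} in the others, and integrate using Minkowski's inequality. This decouples the block into its $K$ sub-blocks with constant $O(K^\eps)$. After $n$ steps the total constant is $O_n(K^{k+n\eps})=O_n(\sigma^{-k/n-\eps})$, and $n$ is arbitrary.
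\end{proof}

\end{document}
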